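# Cremona groups and rationality over arbitrary fields

Claude

*Autonomous unpublished manuscript*

Does the abstract group $\mathrm{Bir}(X)$ tell whether a variety $X$ is rational? Regeta, Urech and van Santen proved that it does when the ground field is uncountable, algebraically closed and of characteristic zero [RUvS]. This article removes the three hypotheses. It has three parts, each of which is used in the next one.

**1.–** The first part bounds the degree of a product of commuting birational transformations of dynamical degree $1$. The bound is *polynomial* in the degrees of the factors and in their number (Theorem 1.2).

**2.–** The second part shows that if a plane Cremona group acts faithfully on $X$, and its ground field is not algebraic over a finite field, then infinitely many translations of the plane act on $X$ as translations along a ruling. The dimension and the ground field of $X$ are arbitrary (Theorem 2.1).

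**3.–** The third part contains the main result. Let $k$ be any field and let $n\geq 3$; the value $n=2$ is allowed if $k$ is not algebraic over a finite field. *If $X$ is a variety over any field, and $\mathrm{Bir}(X)$ is isomorphic to the Cremona group $\mathrm{Cr}_n(k)=\mathrm{Bir}(\mathbb P^n_k)$, then the function field of $X$ is isomorphic to $k(x_1,\dots,x_n)$.* In particular $\mathrm{Cr}_n(k)$ characterizes rational varieties of dimension $n\geq 3$ over finite fields, number fields, local fields and all algebraically closed fields (Theorem 3.3 and Corollary 3.4).

**Conventions.–** Varieties are geometrically integral. For a variety $X$ over $k$, we identify $\mathrm{Bir}(X)$ with the group of $k$-automorphisms of $k(X)$. A field is **locally finite** if it is algebraic over a finite field.

---

## – Part A. –

### Introduction

The obvious bound for the degree of a product of $m$ birational transformations is exponential in $m$. Hu proved that the degrees of the iterates of a single map of dynamical degree $1$ grow at most polynomially [Hu]. We need this for a commuting family, with a bound which is uniform in the family. The proof is an adaptation of Hu's maximum principle.

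## 1. Degrees of commuting transformations

### 1.1. Degrees

Let $X$ be a normal projective variety of dimension $d\geq 1$ over a perfect field, with a very ample class $H$. We consider Cartier divisor classes on birational models of $X$, and identify a class with its pull-backs to higher models. We write $\xi\preceq\eta$ if $\eta-\xi$ is pseudo-effective. The action of $\mathrm{Bir}(X)$ on these classes preserves intersection numbers, nefness and $\preceq$. Set
$$\deg_i(g)=(gH)^i\cdot H^{d-i},\qquad \deg(g)=\deg_1(g).$$
The degree $\deg(\varphi)$ of a nonzero rational function is the degree of its divisor of poles. It is subadditive under products and invariant under inversion, and it bounds the order of every pole of $\varphi$.

Siu's inequality, which is valid in all characteristics (see [Da]), gives $\xi\preceq d\,(\xi\cdot H^{d-1})\,H$ for every nef class $\xi$. Therefore
$$\deg(gh)\leq d\deg(g)\deg(h),\qquad \deg(g\varphi)\leq d\deg(g)\deg(\varphi),\qquad \deg_i(g)\leq (d\deg g)^i(H^d).\tag{1.1}$$

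Say that $g$ is **slow** if $\log\deg(g^n)=o(n)$ as $n\to+\infty$. By (1.1) and Fekete's lemma, it suffices to check this along a subsequence. Conjugates and positive powers of slow elements are slow.

### 1.2. Hu's inequality

**Lemma 1.1.** *Let $f,w\in \mathrm{Bir}(X)$ commute, and let $\kappa\geq d\max(\deg f,\deg f^{-1})$. For $1\leq i\leq d-1$,*
$$\left|\log\frac{\deg_i(w)^2}{\deg_i(fw)\deg_i(f^{-1}w)}\right|\leq 2i(d-i)\,\kappa^{2d+4}\,\frac{\sqrt{\deg_{i-1}(w)\deg_{i+1}(w)}}{\deg_i(w)}.$$

*Proof.* We use the following consequence of the Hodge index theorem, proved in [Hu, §2.3]. Let $A_0,A_1,B_0,B_1$ be nef and big classes on a normal projective variety of dimension $d$, with $\kappa^{-1}A_0\preceq A_1\preceq \kappa A_0$ and $\kappa^{-1}B_0\preceq B_1\preceq \kappa B_0$. Set $A_s=(1-s)A_0+sA_1$, define $B_t$ similarly, and put $P_j(s,t)=A_s^{d-j}\cdot B_t^j$. Then, on $[0,1]^2$,
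$$|\partial_s\partial_t\log P_i|\leq 2i(d-i)\kappa^4\,\frac{\sqrt{P_{i-1}P_{i+1}}}{P_i}.$$

Take $A_0=H$, $A_1=fH$, $B_0=wH$ and $B_1=wfH$ on a common model. The comparisons follow from Siu's inequality. They also give $\kappa^{-d}\leq P_j(s,t)/P_j(0,0)\leq\kappa^d$. Since $f$ and $w$ commute,
$$P_i(0,0)=P_i(1,1)=\deg_i(w),\qquad P_i(0,1)=\deg_i(fw),\qquad P_i(1,0)=\deg_i(f^{-1}w).$$
The lemma follows by integration over the square. ∎

### 1.3. The polynomial bound

**Theorem 1.2.** *Let $f_1,\dots,f_m$ be commuting slow elements of $\mathrm{Bir}(X)$, not necessarily distinct, such that $\deg(f_j^{\pm1})\leq\Delta$ for all $j$. Then*
$$\deg(f_1\cdots f_m)\leq (H^d)\left((d\Delta)^{2d+4}(m+1)^2\right)^{d-1}.$$

*Proof.* Set $\kappa=d\Delta$. For $\mathbf n\in\mathbf N^m$, write $|\mathbf n|=\sum n_j$ and
$$\psi_i(\mathbf n)=\log\frac{\deg_i(f_1^{n_1}\cdots f_m^{n_m})}{(H^d)},\qquad \ell(\mathbf n)=\log\left(\kappa^{2d+4}(|\mathbf n|+1)^2\right).$$
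Fix $\varepsilon>0$. It suffices to prove that
$$\psi_i(\mathbf n)-i(d-i)\,\ell(\mathbf n)-\varepsilon|\mathbf n|\leq 0\qquad(0\leq i\leq d,\ \mathbf n\in\mathbf N^m).$$

Since the $f_j$ are slow, (1.1) gives $\psi_i(\mathbf n)=o(|\mathbf n|)$. So the left-hand side reaches its maximum at some pair $(i,\mathbf n)$. Assume that this maximum is positive. As $\psi_0=\psi_d=0$ and $\psi_i(0)=0$, we have $1\leq i\leq d-1$, and $n_j\geq1$ for some $j$.

Comparing with the pairs $(i\pm1,\mathbf n)$, we get
$$\tfrac12\left(\psi_{i-1}(\mathbf n)+\psi_{i+1}(\mathbf n)\right)-\psi_i(\mathbf n)\leq-\ell(\mathbf n).$$
Let $\mathbf e_j$ be the $j$-th basis vector. Lemma 1.1, applied to $f=f_j$, gives
$$2\psi_i(\mathbf n)-\psi_i(\mathbf n+\mathbf e_j)-\psi_i(\mathbf n-\mathbf e_j)\leq \frac{2i(d-i)}{(|\mathbf n|+1)^2}.$$
Comparing with the pairs $(i,\mathbf n\pm\mathbf e_j)$, we see that the same quantity is at least
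$$-2i(d-i)\log\left(1-\frac1{(|\mathbf n|+1)^2}\right)>\frac{2i(d-i)}{(|\mathbf n|+1)^2}.$$
This is a contradiction. ∎

---

## – Part B. –

### Introduction

Let $K_0$ be a field which is not locally finite, and let $p\geq0$ be its characteristic. Set $K=K_0(y)$, so that $\mathrm{Cr}_2(K_0)$ acts on $K(x)$. For $f\in K$ and $\lambda\in K^*$, define two $K$-automorphisms of $K(x)$ by
$$T_f(x)=x+f,\qquad M_\lambda(x)=\lambda^{-1}x.$$
They satisfy $M_\lambda T_fM_\lambda^{-1}=T_{\lambda f}$. More generally, a **translation** of a purely transcendental extension $F(s_1,\dots,s_r)$ is an $F$-automorphism $s\mapsto s+z$ with $z\in F^r$.

**Theorem 2.1.** *Let $X$ be a variety over a field $k'$, and let $\Phi\colon\mathrm{Cr}_2(K_0)\to\mathrm{Bir}(X)$ be an injective homomorphism. Then $k'$ has characteristic $p$. Moreover, there are an infinite subgroup $A$ of $\{T_f\,;\,f\in K_0\}$, a subfield $F\supset k'$ of $k'(X)$, and an integer $r\geq1$ such that*

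1. *$k'(X)=F(s_1,\dots,s_r)$, where the $s_i$ are algebraically independent over $F$;*
2. *$\Phi(A)$ is a group of translations which is Zariski dense in $\mathbb A^r_F$.*

*In particular, $X$ is ruled.*

An uncountable subgroup of $\mathrm{Bir}(X)$ contains infinitely many elements of the same degree. Here is the substitute for this fact. The conjugates of a translation by the first $N$ powers of a homothety have exponentially many products, and by Theorem 1.2 these products have polynomial degree. Property (T) provides a linear space in which the two growth rates can be compared.

The use of property (T) comes from Cantat and Cornulier [CC]. In characteristic zero, the final dimension count is the one used by Urech for polynomial automorphisms [Ur].

## 2. From a faithful action to a ruling

### 2.1. A finitely generated subgroup

If $p=0$, set $a=6$. If $p>0$, let $a\in K_0$ be transcendental over $\mathbf F_p$. Let $R$ be the subring of $K_0$ generated by $a^{\pm1}$, and let $\Gamma$ be the image of $\mathrm{SL}_3(R)$ in $\mathrm{PGL}_3(K_0)$. The group $\mathrm{SL}_3(R)$ is an $S$-arithmetic lattice. It has property (T), and its non-central normal subgroups have finite index [Ma].

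Set $t=M_a$, so that $t^3\in\Gamma$. Let $h$ be the automorphism which fixes $K_0(x)$ and maps $y$ to $ay$. Then
$$h^nM_y^nh^{-n}M_y^{-n}=t^{n^2}.\tag{2.1}$$
We only use the restriction of $\Phi$ to the finitely generated group $\Lambda=\langle\Gamma,t,h,M_y\rangle$, and we omit $\Phi$ from the notation.

If $p>0$ and $k'$ has a different characteristic, our goal is a contradiction, so we may adjoin the $p$-th roots of unity to $k'$. Thus, whenever $p>0$, we assume that $z^p-1$ splits over $k'$.

Choose generators $z_j$ of $k'(X)$ over $k'$. Let $k_0\subset k'$ be a finitely generated field containing these roots of unity and the coefficients of the formulas for the generators of $\Lambda$ and their inverses. Then $\Lambda$ acts faithfully on the finitely generated field
$$L=k_0(z_1,z_2,\dots),\qquad\text{and}\qquad k'(X)=k'L.$$
The algebraic closure $k_1$ of the prime field in $L$ is a number field or a finite field, and it lies in $k'$. Let $X_0$ be a normal projective model of $L/k_1$, of dimension $d$. Degrees are computed on $X_0$.

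By (1.1) and (2.1), $t$ and $t^{-1}$ are slow. Each $T_f$ with $f\in R$ is slow too. Indeed, it has finite order if $p>0$, and $T_f^{6^n}=t^nT_ft^{-n}$ if $p=0$.

### 2.2. An invariant set of divisors

Let $S$ be the set of prime divisors of $X_0$, viewed inside the set of all normalized discrete valuations of $L/k_1$. For $g\in\Gamma$, the symmetric difference of $gS$ and $S$ is finite. So $\Gamma$ acts isometrically on the affine Hilbert space $\mathbf 1_S+\ell^2$, and by property (T) it fixes a point $\xi$. The set $S'=\{\xi>1/2\}$ is $\Gamma$-invariant, and it differs from $S$ by finitely many elements.

Let $\mathrm{div}'\colon L^*\to\mathbf Z^{(S')}$ be the divisor map. Its kernel $\mathcal O^*$ is the group of **units**, and its cokernel is denoted by $\mathrm{Cl}(S')$.

**Lemma 2.2.** *A finite index subgroup $\Gamma'$ of $\Gamma$ acts trivially on $\mathrm{Cl}(S')$ and on $\mathcal O^*$.*

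*Proof.* The divisor class group of a normal variety over a number field or a finite field is finitely generated (see [Ka]). Hence so is $\mathrm{Cl}(S')$. The group $\mathcal O^*/k_1^*$ embeds in $\mathbf Z^{S\setminus S'}$, so it is also finitely generated.

Abelian subgroups of $\mathrm{GL}_m(\mathbf Z)$ are finitely generated, and $(R,+)$ is not. So the kernel of a homomorphism $\mathrm{SL}_3(R)\to\mathrm{GL}_m(\mathbf Z)$ contains a non-trivial elementary matrix, and has finite index. Thus a finite index subgroup of $\Gamma$ acts trivially on $\mathrm{Cl}(S')$ and on $\mathcal O^*/k_1^*$. It multiplies each unit by a character, which has finite order by property (T). We intersect the kernels of these characters for a finite set of units generating $\mathcal O^*/k_1^*$. ∎

Choose $\tau=t^e\in\Gamma'$ with $e\geq1$, and $u=T_f\in\Gamma'$ with $f\in R\setminus\{0\}$. Set
$$b=a^e,\qquad u_i=\tau^iu\tau^{-i}=T_{b^if},\qquad V=\langle u_i\,;\,i\in\mathbf Z\rangle.$$

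When $p>0$, we refine this choice. The subgroups of $V$ normalized by $\tau$ correspond to the ideals of the principal ring $\mathbf F_p[b^{\pm1}]$. So a non-trivial one has finite index and is generated by the $\tau$-conjugates of one element. Since $L$ is finitely generated, the algebraic closure of $L^V$ in $L$ is finite over $L^V$. Replacing $V$ by the kernel of its action on this closure, and changing $u$ accordingly, we obtain:

**(F)** *If $p>0$, the field $F=L^V$ is algebraically closed in $L$. It is $\tau$-invariant, and it is the fixed field of every non-trivial subgroup of $V$ normalized by $\tau$.*

### 2.3. Linearization

Choose an effective very ample divisor $D$ on $X_0$ whose support contains $S\setminus S'$, and set $E_0=H^0(X_0,D)\subset L$. Denote by $E_0^m$ the $k_1$-span of the products of $m$ elements of $E_0$. Replacing $D$ by a multiple, we may assume that $H^0(X_0,mD)=E_0^m$ for all $m\geq1$.

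Let $D_0\in\mathbf N^{(S')}$ agree with $D$ on $S\cap S'$. On $S'\setminus S$, we take its coefficients so large that $\mathrm{div}'\varphi+D_0\geq0$ for all nonzero $\varphi\in E_0$. Set $q=b-1$ if $p=0$, and $q=p$ otherwise. Then $E_0$ is contained in the vector space
$$\mathcal M=\{\varphi\in L^*\,;\,\mathrm{div}'\varphi+qD_0\geq0\}\cup\{0\}.$$
On $X_0$, the poles of an element of $\mathcal M$ lie in the support of $D$. Hence
$$\varphi\in\mathcal M\ \text{ and }\ \deg\varphi\leq m\quad\Longrightarrow\quad\varphi\in E_0^m.\tag{2.2}$$

A **lift** of $g\in\Gamma'$ is an operator $\varphi\mapsto c\cdot g(\varphi)$ of $L$, with $c\in L^*$. We write it $cg$ and call $c$ its **multiplier**.

**Lemma 2.3.** *There are lifts $\tilde u$ of $u$ and $\tilde\tau$ of $\tau$, inducing automorphisms of $\mathcal M$, such that the operators $\tilde u_i=\tilde\tau^i\tilde u\tilde\tau^{-i}$ have the following properties. If $p=0$, then $\tilde u_i=\tilde u^{b^i}$ for $i\geq0$. If $p>0$, they commute and $\tilde u_i^p=1$.*

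*Proof.* By Lemma 2.2, each $g\in\Gamma'$ has a lift $cg$ with $\mathrm{div}'c=gD_0-D_0$. These lifts form a central extension of $\Gamma'$ by $\mathcal O^*$. The map $\rho\colon cg\mapsto c^qg$ is a homomorphism, and its values preserve $\mathcal M$. Pick lifts $\hat u$ and $\hat\tau$ in this extension, and set $\tilde\tau=\rho(\hat\tau)$.

If $p=0$, then $\hat\tau\hat u\hat\tau^{-1}=\epsilon\hat u^b$ for some unit $\epsilon$. With $\tilde u=\epsilon\rho(\hat u)$ we get $\tilde\tau\tilde u\tilde\tau^{-1}=\epsilon^b\rho(\hat u)^b=\tilde u^b$.

If $p>0$, then $\hat u^p$ is a unit $\epsilon$, and $\tilde u=\epsilon^{-1}\rho(\hat u)$ satisfies $\tilde u^p=1$. The commutator of two conjugates $\hat u_i=\hat\tau^i\hat u\hat\tau^{-i}$ and $\hat u_j$ is a unit $\omega$, and $\omega^p=[\hat u_i^p,\hat u_j]=1$. So $[\tilde u_i,\tilde u_j]=\omega^p=1$. ∎

Set $\nu=b$ if $p=0$, and $\nu=p$ otherwise. Let $W_N$ be the set of products $\tilde u_0^{n_0}\cdots\tilde u_{N-1}^{n_{N-1}}$ with $0\leq n_i<\nu$.

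**Lemma 2.4.** *There is an integer $\gamma$ such that $\tilde gE_0\subset E_0^{N^\gamma}$ for all $N\geq2$ and $\tilde g\in W_N$.*

*Proof.* Call a quantity *polynomial* if it is bounded by a fixed power of $N$. Let $0\leq i<N$. By Theorem 1.2 the degrees of $\tau^{\pm i}$ are polynomial, hence so are those of $u_i^{\pm1}$. The $u_i$ are slow and commute. So, by Theorem 1.2 again, every product of at most $\nu N$ of them has polynomial degree.

The multiplier of $(c_1g_1)\cdots(c_mg_m)$ is
$$c_1\cdot g_1(c_2)\cdots(g_1\cdots g_{m-1})(c_m).$$
With (1.1), this shows that the multiplier $\beta_i$ of $\tilde\tau^i$ has polynomial degree. If $c$ is the multiplier of $\tilde u$, that of $\tilde u_i$ is $\beta_i\,\tau^i(c)/u_i(\beta_i)$, so its degree is polynomial. The displayed formula then gives the same conclusion for every $\tilde g\in W_N$. Thus $\deg(\tilde g\varphi)$ is polynomial for $\varphi\in E_0$, and (2.2) applies. ∎

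The next two subsections prove the following statement.

**Proposition 2.5.** *The field $L$ has characteristic $p$. There is an infinite subgroup $A\subset V$ whose fixed field $F$ is algebraically closed in $L$, and a finite dimensional $F$-subspace $E\subset L$, such that $L=F(E)$ and $A$ acts on $E$ by unipotent transformations.*

### 2.4. Characteristic zero

Assume $p=0$, and let $\varphi\in E_0$. By Lemmas 2.3 and 2.4, the $b^N$ vectors $\tilde u^n\varphi$ with $0\leq n<b^N$ lie in a space of dimension $O(N^{\gamma d})$. For large $N$ they are linearly dependent over $k_1$. So $E_0$ is contained in a finite dimensional $\tilde u$-invariant $k_1$-subspace $E'\subset L$.

Let $\mathcal H$ be the Zariski closure of the group generated by $\tilde u$ in $\mathrm{PGL}(E'\otimes\overline{k_1})$. It acts faithfully on the birational image of $X_0$ defined by $E'$. The relation $\tau g=g^b\tau$ is Zariski closed in $g\in\mathcal H$, and it holds for the powers of $u$. So it holds on $\mathcal H$, and $g\mapsto g^b$ is injective on $\mathcal H(\overline{k_1})$. Since $6$ divides $b$, the group $\mathcal H$ contains no non-trivial torus, whatever the characteristic of $k_1$.

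Thus some positive power $\tilde u^m$ is the product of a scalar and a unipotent operator on $E'$. As $u$ has infinite order, $k_1$ has characteristic zero. The scalar is the only eigenvalue of $\tilde u^m$, so it lies in $k_1$, and there is an eigenvector $\varphi_0\in E'$. Then $u^m$ is unipotent on $\varphi_0^{-1}E'$.

Replacing $m$ by a multiple, we may assume that $u^m$ acts trivially on the algebraic closure of its fixed field in $L$. Proposition 2.5 holds with $A=\langle u^m\rangle$ and with $E$ the $F$-span of $\varphi_0^{-1}E'$.

### 2.5. Positive characteristic

Assume $p>0$, and let $F$ be the field from (F). The group $V_N=\langle u_0,\dots,u_{N-1}\rangle$ has order $p^N$. For $\varphi\in L$, let $\delta(\varphi)$ be the least $m\geq1$ such that $\varphi$ is a quotient of two elements of the $F$-span $FE_0^m$.

**Lemma 2.6.** *Let $\alpha\geq1$ be an integer. If $N$ is large, every $V_N$-invariant function $\varphi$ with $\delta(\varphi)\leq N^\alpha$ belongs to $F$.*

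*Proof.* Let $n\geq1$ be the transcendence degree of $L/F$, so that $\dim_F FE_0^m\leq Cm^n$ for some constant $C$.

We start with a Bézout estimate. Let $\varphi_1,\dots,\varphi_n$ be a transcendence basis of $L/F$ with $\delta(\varphi_i)\leq m$, and let $\eta_1,\dots,\eta_l\in L$ be linearly independent over $F(\varphi_1,\dots,\varphi_n)$. The $lj^n$ products of an $\eta_i$ and of a monomial of degree $<j$ in each of $\varphi_1,\dots,\varphi_n$ are independent over $F$. After clearing denominators, they lie in $FE_0^{nmj+C'}$, where $C'$ does not depend on $j$. Letting $j$ go to infinity, we get $l\leq C(nm)^n$.

Any algebraically independent family $\varphi_1,\dots,\varphi_\mu$ can be completed to a transcendence basis by elements of $E_0$. So, if $\delta(\varphi_i)\leq m$ for all $i$, the algebraic closure of $F(\varphi_1,\dots,\varphi_\mu)$ in $L$ has degree at most $C(nm)^n$ over this field.

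Since $\tau F=F$, there is an integer $\kappa\geq1$ with $\delta(\tau^{-1}\varphi)\leq\kappa\,\delta(\varphi)$ for all $\varphi$. Take $N>n$. For $0\leq j\leq n$, let $F_j$ be the algebraic closure in $L$ of the field generated by the $V_{N-j}$-invariant functions with $\delta\leq\kappa^jN^\alpha$. If $\varphi$ is $V_{N-j}$-invariant, then $\tau^{-1}\varphi$ is $V_{N-j-1}$-invariant. Hence
$$F\subset F_j\subset F_{j+1}\qquad\text{and}\qquad\tau^{-1}F_j\subset F_{j+1}.$$

Suppose that $F_0\neq F$. The transcendence degrees of the $n+1$ fields $F_j$ over $F$ lie between $1$ and $n$, so $F_j=F_{j+1}$ for some $j$. Then $\tau^{-1}F_j\subset F_j$. This is an equality, because both fields are algebraically closed in $L$ and have the same transcendence degree over $F$. As $F_j$ is invariant under $u_0$, it is invariant under $V$.

The group $V_{N-j}$ fixes a transcendence basis of $F_j/F$ whose elements satisfy $\delta\leq\kappa^nN^\alpha$. By the Bézout estimate, its image in $\mathrm{Aut}(F_j)$ has order $O(N^{\alpha n})$. For large $N$ this is less than $p^{N-n}$. So the kernel of the action of $V$ on $F_j$ is non-trivial. It is normalized by $\tau$, and (F) gives $F_j=F$, a contradiction. ∎

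By Lemma 2.3, $W_N$ is a group of $F$-linear operators, isomorphic to $V_N$. Set
$$E_N=\sum_{\tilde g\in W_N}F\,\tilde gE_0\ \subset\ FE_0^{N^\gamma}.$$

Suppose that the characteristic of $L$ is not $p$. Since $F$ contains the $p$-th roots of unity, $E_N$ has a basis of eigenvectors for $W_N$. If $\varphi$ and $\varphi'$ are two of them, then $(\varphi/\varphi')^p$ is $V_N$-invariant, and it satisfies $\delta\leq pN^\gamma$. For large $N$ it lies in $F$ by Lemma 2.6, and so does $\varphi/\varphi'$. Then $\dim_F E_N=1$ and $L=F$, which is absurd.

So $L$ has characteristic $p$, and the image $B$ of the group algebra $F[W_N]$ in $\mathrm{End}_F(E_{N+1})$ is a commutative local algebra with residue field $F$. Let $N$ be large. By Lemma 2.6, the quotient of two nonzero $W_N$-invariant vectors of $E_{N+1}$ lies in $F$. So the invariant vectors form a line. By duality and Nakayama's lemma, the dual of $E_{N+1}$ is a cyclic $B$-module. Therefore every endomorphism of $E_{N+1}$ which commutes with $B$ belongs to $B$.

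In particular $\tilde u_N$ acts on $E_{N+1}$ as an element of $B$. Hence it preserves $E_N$, and $E_{N+1}=E_N$.

Let $E'$ be the stable value of the $E_N$. The group $\bigcup_NW_N$ acts on $E'$ by commuting unipotent operators, so it fixes a vector $\varphi_0\neq0$. Set $A=\bigcup_NV_N$ and $E=\varphi_0^{-1}E'$. The fixed field of $A$ is $F$ by Lemma 2.6. This completes the proof of Proposition 2.5. ∎

### 2.6. The Zariski closure of $A$

Let $\mathcal U$ be the Zariski closure of $A$ in $\mathrm{GL}(E)$. It is a smooth commutative unipotent group over $F$. Replacing $A$ by a finite index subgroup does not change $F$, so we may assume that $\mathcal U$ is connected. If $p=0$, then $\mathcal U\simeq\mathbb G_a$. If $p>0$, the field $F$ need not be perfect, and twisted forms of vector groups have to be excluded.

**Lemma 2.7.** *The group $\mathcal U$ is isomorphic to $\mathbb G_a^r$ over $F$, for some $r\geq1$.*

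*Proof.* Assume $p>0$, so that $k_1$ is finite. A smooth connected unipotent group is **wound** if it contains no subgroup isomorphic to $\mathbb G_a$. We use three facts.

- A smooth connected commutative linear group killed by $p$ is the product of a vector group and a wound group [CGP, Appendix B].
- A wound group remains wound over any separable extension [CGP, Appendix B].
- If $\mathcal W$ is a commutative wound group over $L$, and $v$ is the valuation of a prime divisor of $X_0$, then $\mathcal W(L)$ is bounded for $v$ [BLR, §10.2, Theorem 1].

Write $\mathcal U=\mathbb G_a^r\times\mathcal W$ with $\mathcal W$ wound. A field is separable over the fixed field of any group of automorphisms, so $\mathcal W$ remains wound over $L$.

We claim that the matrix coefficients of $A$ lie in a finitely generated $k_1$-algebra. Choose a basis $e_1,\dots,e_m$ of $E'$ inside $\bigcup_NW_NE_0$. For $g\in A$, let $\tilde g$ be its lift in $\bigcup_N W_N$, and write $\tilde ge_j=\sum_ia_{ij}(g)e_i$ with $a_{ij}(g)\in F$. By Lemma 2.4, all the $\tilde ge_j$ lie in $k_1[E_0]$.

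The vectors $(ge_1,\dots,ge_m)$, for $g\in A$, span $L^m$. Indeed, their orthogonal is an $A$-invariant subspace, hence is defined over $F$, and the $e_i$ are independent over $F$. So there are $g_1,\dots,g_m\in A$ with $\Delta=\det(\tilde g_le_i)\neq0$. Cramer's rule, applied to the equations
$$\tilde g_l\tilde ge_j=\sum_ia_{ij}(g)\,\tilde g_le_i,$$
gives $a_{ij}(g)\in k_1[E_0,\Delta^{-1}]$. This proves the claim.

Embed $\mathcal W$ in an affine space. By the claim, the coordinates of the projections to $\mathcal W$ of the elements of $A$ have their poles on a fixed finite set of prime divisors of $X_0$. By the third fact, the orders of these poles are bounded. So these coordinates lie in a finite dimensional vector space over the finite field $k_1$. Thus the projection of $A$ is finite. It is Zariski dense in the connected group $\mathcal W$, so $\mathcal W$ is trivial. Finally $r\geq1$, because $A$ is infinite. ∎

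### 2.7. Proof of Theorem 2.1

The extension $L/F$ is separable and $F$ is algebraically closed in $L$. So $\mathcal X=\mathrm{Spec}\,F[E]$ is geometrically integral. The group $\mathcal U$ acts on $\mathcal X$, and the invariant rational functions over $\overline F$ are constant. By Rosenlicht's theorem there is a dense orbit. Orbits of unipotent groups on affine varieties are closed, so $\mathcal X$ is homogeneous.

Since $\mathcal U$ is commutative, the stabilizer subgroup scheme of a geometric point acts trivially on $\mathcal X$, hence on $E$. It is therefore trivial. So $\mathcal X$ is a torsor under $\mathbb G_a^r$, and such a torsor is trivial. This gives $L=F(s_1,\dots,s_r)$, with $A$ acting as a Zariski dense group of translations.

Let $F'$ be the fixed field of $A$ in $k'(X)$. It contains $k'$ and $F$, so $k'(X)=F'(s_1,\dots,s_r)$. A polynomial relation $P(s)=0$ over $F'$ implies $P(s+z)=0$ for every translation vector $z$ of $A$, and then $P=0$ by density. The theorem holds with the field $F'$. ∎

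---

## – Part C. –

### Introduction

Déserti proved that the automorphisms of $\mathrm{Cr}_2(\mathbf C)$ are inner up to field automorphisms [De]. Cantat showed that a complex variety $X$ of dimension $n$ with $\mathrm{Bir}(X)\simeq\mathrm{Cr}_n(\mathbf C)$ is rational [Ca]. The $p$-adic method of Cantat and Xie [CX] reaches countable fields of characteristic zero, but it also requires $\dim X\leq n$.

The assumption on the dimension was removed in [RUvS], over uncountable algebraically closed fields of characteristic zero. Over $\mathbf C$, that result was extended to all ruled varieties in [CERUvS]. To our knowledge, the problem remained open over every countable field, and over every field of positive characteristic. We prove the following (see Theorem 3.3).

**Theorem.** *Let $X$ and $Y$ be varieties over arbitrary fields, and assume that the function field of $Y$ is not locally finite. If $\mathrm{Bir}(X)$ and $\mathrm{Bir}(\mathbb P^2\times Y)$ are isomorphic groups, then $X$ and $\mathbb P^2\times Y$ have isomorphic function fields.*

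The hypothesis on $Y$ is automatic when $\dim Y\geq1$. As in [De], the field is recovered from a maximal group of translations and its normalizer.

## 3. Isomorphisms

### 3.1. Translations and semilinear maps

**Lemma 3.1.** *Let $F$ be an infinite field, let $Z$ be the group of all translations of $L=F(s_1,\dots,s_r)$, and let $A\subset Z$ be Zariski dense. Let $g$ be an automorphism of the field $L$.*

1. *If $g$ commutes with $A$ and is the identity on $F$, then $g\in Z$.*
2. *If $g$ commutes with $Z$, then $g\in Z$.*
3. *Assume $r=1$, and write $s=s_1$. If $g$ normalizes $A$, then $gF=F$ and $g(s)=\lambda s+\mu$ with $\lambda\in F^*$ and $\mu\in F$. Moreover $g$ normalizes $Z\simeq F$, and acts on it by $z\mapsto\lambda^{-1}g(z)$.*

*Proof.* By density, $L^A=F$. In (1), each $g(s_i)-s_i$ is $A$-invariant, so it lies in $F$.

In (2), $g$ preserves $F$, and $\varphi=g(s_1)$ satisfies $\varphi(s+z)=\varphi(s)+g(z_1)$ for all $z\in F^r$. Evaluate this identity at a point of $F^r$ where $\varphi$ is regular. We find that $g|_F$ is given by a rational function of one variable with no pole in $F$. The same is true of its inverse, so this function is a polynomial of degree $1$. It fixes $0$ and $1$, hence $g|_F$ is the identity, and (1) applies.

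In (3), $g$ preserves $F$, so $g(s)$ generates $L$ over $F$ and is a homography in $s$. Each element of $A$ changes $g(s)$ by an additive constant. So the pole of $g(s)$ is $A$-invariant, and it is $\infty$. The last assertion is a direct computation. ∎

A **semilinear map** of a field $K$ is a map $z\mapsto\lambda\sigma(z)$, with $\lambda\in K^*$ and $\sigma$ an automorphism of $K$.

**Lemma 3.2.** *Let $Q$ be a group of semilinear maps of $K$ such that $(g-1)(h-1)=0$ for all $g,h\in Q$. Then $\lambda\sigma\mapsto\sigma$ is injective on $Q$, and $Q$ has at most two elements.*

*Proof.* An element $\lambda$ of the kernel satisfies $(\lambda-1)^2=0$, so $\lambda=1$. By Dedekind's independence of characters, the elements of $Q$ are then linearly independent over $K$. The relation $gh+1=g+h$ forces $gh=1$ whenever $g\neq1$ and $h\neq1$. ∎

### 3.2. Recovering the function field

Let $Y$ be a variety over a field $k$. Set $K_0=k(Y)$ and $K=K_0(y)$, and let $G=\mathrm{Bir}(\mathbb P^2\times Y)$ act on $K(x)$. The **Jonquières group** $J$ is the stabilizer of the subfield $K$ in $G$. Let $w$ be the $K_0$-automorphism exchanging $x$ and $y$.

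**Theorem 3.3.** *Assume that $K_0$ is not locally finite. Let $X$ be a variety over a field $k'$, and let $\Phi\colon G\to\mathrm{Bir}(X)$ be a group isomorphism. There is a field isomorphism $\Theta\colon K_0(x,y)\to k'(X)$ such that $\Phi(g)=\Theta g\Theta^{-1}$ for every $g$ in the group generated by $J$ and $w$.*

*Proof.* Let $U=\{T_f\,;\,f\in K\}$, and let $\mathcal N$ be its normalizer in $G$. By Lemma 3.1(3), $\mathcal N$ consists of the elements of $J$ which are affine in $x$. Each $g\in\mathcal N$ acts on $U\simeq K$ by a semilinear map $\bar g$, and $\bar g=1$ only if $g\in U$.

Apply Theorem 2.1 to the subgroup $\mathrm{Cr}_2(K_0)$ of $G$. We get $A$, $F$ and $s_1,\dots,s_r$. The field $F$ is infinite, because $A$ is. Let $Z\subset\mathrm{Bir}(X)$ be the group of all translations of $F(s_1,\dots,s_r)$.

**Step 1: $\Phi(U)=Z$.** The centralizer of $\Phi(A)$ acts on $F$, and by Lemma 3.1(1) the kernel of this action is $Z$. So $Z_0=\Phi^{-1}(Z)$ is an abelian normal subgroup of the centralizer $C$ of $A$ in $G$. Since $A$ is infinite, it is Zariski dense in $\mathbb A^1_K$, and Lemma 3.1(3) gives $U\subset C\subset\mathcal N$.

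For $g\in Z_0$ and $f\in K$, the commutator $gT_fg^{-1}T_f^{-1}=T_{(\bar g-1)f}$ lies in $Z_0$. So it commutes with every $h\in Z_0$, which means that $(\bar h-1)(\bar g-1)=0$. By Lemma 3.2, the group $\overline{Z_0}$ has at most two elements.

Suppose that it has a non-trivial element $\lambda\sigma$; then $\sigma\neq1$. The maps $y\mapsto\alpha y+\beta$, with $\alpha\in K_0^*$ and $\beta\in K_0$, belong to $C$. So they normalize $\overline{Z_0}$, and they commute with $\sigma$. By Lemma 3.1(2), $\sigma$ is a translation of $K_0(y)$. It commutes with the homotheties, so $\sigma=1$, a contradiction.

Thus $Z_0\subset U$. Then $\Phi(U)$ commutes with $Z$, and Lemma 3.1(2) gives $\Phi(U)=Z$. Consequently $\Phi(\mathcal N)$ is the normalizer of $Z$.

**Step 2: $r=1$.** Otherwise, the transvections $s_1\mapsto s_1+cs_2$, with $c\in F$, normalize $Z$. They induce an infinite group of automorphisms of $Z$ satisfying $(g-1)(h-1)=0$. Transported to $U$, these become semilinear maps of $K$, against Lemma 3.2. We now write $s=s_1$.

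**Step 3: the isomorphism $\Theta$.** Define an additive bijection $\theta\colon K\to F$ by $\Phi(T_f)(s)=s+\theta(f)$. Rescaling $s$, we may assume that $\theta(1)=1$. For $\lambda\in K^*$, the map $\mu_\lambda\colon z\mapsto\theta(\lambda\theta^{-1}(z))$ is the action of $\Phi(M_\lambda)$ on $Z$. So it is semilinear.

If $\lambda\neq0,-1$, then $\mu_\lambda+1=\mu_{\lambda+1}$, and the independence of characters forces $\mu_\lambda$ to be $F$-linear. This is also true for $\lambda=-1$. Evaluating at $1$, we see that $\mu_\lambda$ is the multiplication by $\theta(\lambda)$. Thus $\theta$ is a field isomorphism. We extend it to $\Theta\colon K(x)\to F(s)$ by $\Theta(x)=s$.

**Step 4: comparison with $\Phi$.** For $g\in G$, set $\Psi(g)=\Theta^{-1}\Phi(g)\Theta$. If $\Psi$ is the identity on a subgroup $Q$, and $g$ normalizes $Q$, then $\Psi(g)g^{-1}$ centralizes $Q$. As $\Psi$ is the identity on $U$, Lemma 3.1(2) gives $\Psi(M_\lambda)\in UM_\lambda$.

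Fix $\lambda_0\neq1$ in $K^*$. All elements of $UM_{\lambda_0}$ are conjugate under $U$. So, after adding an element of $F$ to $s$, we have $\Psi(M_{\lambda_0})=M_{\lambda_0}$. Since $\Psi(M_\lambda)$ commutes with $M_{\lambda_0}$, we get $\Psi(M_\lambda)=M_\lambda$ for every $\lambda$.

By Lemma 3.1(2), the group generated by $U$ and the $M_\lambda$ has a trivial centralizer among the automorphisms of $K(x)$. It is normal in $\mathcal N$, so $\Psi$ is the identity on $\mathcal N$. The subgroup of $\mathcal N$ generated by the translations and the diagonal maps of $K_0(x,y)$ also has a trivial centralizer, and $w$ normalizes it. So $\Psi(w)=w$.

Finally, $J$ is generated by $\mathcal N$ and $x\mapsto1/x$. The latter is the conjugate by $w$ of $y\mapsto1/y$, which belongs to $\mathcal N$. ∎

### 3.3. Rational varieties

**Corollary 3.4.** *Assume that $n\geq3$, or that $n=2$ and $k$ is not locally finite. Let $X$ be a variety over a field $k'$ such that $\mathrm{Bir}(X)\simeq\mathrm{Cr}_n(k)$. Then $k'\simeq k$, and $X$ is birational to $\mathbb P^n$ over $k'$, in each of the following cases:*

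1. *$k$ is algebraic over its prime field, or algebraically closed, or a local field;*
2. *$k'=k$, and $k$ has finite transcendence degree over its prime field;*
3. *$\dim X\leq n$.*

*Moreover, for any field $k'$ and any $m$, the group $\mathrm{Cr}_m(k')$ is isomorphic to $\mathrm{Cr}_n(k)$ if and only if $m=n$ and $k'\simeq k$.*

*Proof.* Apply Theorem 3.3 to $Y=\mathbb P^{n-2}$. The group generated by $J$ and $w$ contains $U$ and all permutations of the $n$ variables, so its fixed field is $k$. Since $\mathrm{Bir}(X)$ fixes $k'$, we get $k'\subset\Theta(k)$.

The extension $\Theta(k)/k'$ is finitely generated, of transcendence degree $\dim X-n$, and $k'$ is algebraically closed in it. If this degree is zero, then $\Theta(k)=k'$ and we are done. This covers (2) and (3).

Otherwise, $k$ is a function field in at least one variable. Then $k$ is not algebraic over its prime field. It also has infinitely many inequivalent discrete valuations, so $k^*/(k^*)^\ell$ is infinite for every prime $\ell$. This excludes algebraically closed fields and local fields, and proves (1).

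For the last assertion, take $X=\mathbb P^m_{k'}$. We have just seen that $m\geq n$. If $m>n$, then $m\geq3$, and exchanging the two groups gives $n\geq m$, which is absurd. So $m=n$ and (3) applies. The converse is clear. ∎

**Example 3.5.** Some condition is needed to match the ground fields. Let $C$ be a smooth projective curve of genus $\geq2$ over $k'$, with no non-trivial automorphism. Then $X=\mathbb P^n\times C$ is not rational over $k'$, and $\mathrm{Bir}(X)=\mathrm{Cr}_n(k'(C))$.

Over an algebraically closed field, $J$ and $w$ generate $\mathrm{Cr}_2(k)$ by the Noether–Castelnuovo theorem. So Theorem 3.3 and the proof of Corollary 3.4 give the following extension of Déserti's theorem, which applies for instance to $k=\overline{\mathbf Q}$.

**Corollary 3.6.** *Let $k$ be an algebraically closed field which is not locally finite. Every automorphism of $\mathrm{Cr}_2(k)$ is the composition of an inner automorphism and of one induced by an automorphism of $k$.*

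### 3.4. The remaining cases

The second variable $y$ provides both property (T) and the relation (2.1), and these require an element of infinite order in $K_0^*$. So the proof does not cover $\mathrm{Cr}_1(k)$, nor $\mathrm{Cr}_2(k)$ over a locally finite field.

**Question.–** *Does $\mathrm{Bir}(\mathbb P^1\times Y)$ determine the function field of $\mathbb P^1\times Y$ whenever $k(Y)$ is not locally finite?*
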